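\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{Th}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{claim}{Claim}
\newtheorem{case}[theorem]{Case}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\mult}{mult}
\newcommand{\f}{\varphi}
\newcommand{\I}{\mathcal{I}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\g}{\mathfrak{g}}
\renewcommand{\O}{\mathcal{O}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\st}{\chi_{\mathrm{st}}}
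\newcommand{\rat}{\dashrightarrow}

\title{Birational and Cremona equivalence of smooth hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

Let $X$ and $X'$ be subvarieties of the complex projective space $\P^n$, and let $\f:X\rat X'$ be a birational map. An old problem is to decide whether $\f$ comes from a Cremona transformation of $\P^n$, or at least whether $X$ and $X'$ are Cremona equivalent (CE), see Definition~\ref{def:CE}. Mella and Polastri proved that birational varieties of codimension at least two are always CE, \cite{MP1}. For divisors this is false, and the positive results concern mostly curves and surfaces. Plane curves CE to a line are detected by their adjoint systems, \cite{Co}. Surfaces CE to a plane are characterized in \cite{MP2}, and Mella used this to linearize every rational quartic surface, \cite{Me1}. He later showed that, for rational surfaces, negative log Kodaira dimension is not enough, \cite{Me2}.

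In higher dimension the problem is open already for smooth hypersurfaces. When $n\geq4$, birational maps between smooth hypersurfaces of degree $d\geq n+1$ are linear. When $d\leq n$ the adjoint systems of the pair $(\P^n,X)$ are empty and give no information. The best studied case is that of cubic fourfolds. The very general one is irrational, \cite{KKPY}, while special ones carry many birational maps, and Cremona transformations appear repeatedly behind these maps. The birational cubics of Fan--Lai, \cite{FL}, and of Brooke--Marquand, \cite{BM}, are CE. The rational cubics of Russo--Staglian\`o, \cite{RS}, come with a congruence of rational curves that makes them CE to a hyperplane. My first result shows that this is a general phenomenon.

\begin{Th}\label{th:1}
Let $X,X'\subset\P^n$, $n\geq 4$, be smooth hypersurfaces with $\deg X\geq \frac{n+1}2$. Assume that $\deg X'\geq\frac{n+1}2$ or that $X'$ is a hyperplane. Then every birational map $X\rat X'$ is the restriction of a Cremona transformation of $\P^n$.
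\end{Th}

In particular smooth hypersurfaces of $\P^4$ or of $\P^5$ are birational if and only if they are CE, and \emph{a smooth cubic fourfold is rational if and only if it is CE to a hyperplane}, see Corollary~\ref{cor:cubic}. The theorem fails in $\P^3$, where Oguiso found isomorphic smooth quartics that are not CE, \cite{Og}.

When the inequality is strict, the same method gives the complete birational classification.

\begin{Th}\label{th:2}
Let $X\subset\P^n$, $n\geq4$, be a smooth hypersurface of degree $d>\frac{n+1}2$. Then every smooth hypersurface of $\P^n$ birational to $X$ is projectively equivalent to $X$.
\end{Th}

No generality is assumed. For instance two smooth quartic fourfolds, or two smooth quartic fivefolds, are birational only if they are isomorphic. Cubic fourfolds show that equality cannot be allowed in the bound.

In the Fano range Theorem~\ref{th:2} was known for cubic threefolds, by Clemens--Griffiths \cite{CG}. The method of maximal singularities gave it for $d=n$, \cite{IM}, \cite{dF}, and for general hypersurfaces of degree $n-1$ and large dimension, \cite{Pu}. Voisin recently proved a stable version for very general cubic and quartic threefolds, \cite{Vo}. Comparing $X$ with a hyperplane, the theorem includes the irrationality of $X$. This was asked for, in the same range, by Katzarkov and Kontsevich, and was obtained for fourfolds through quantum cohomology by Cai--Harder--Lee, see \cite{CHL}.

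The proofs carry the ambient variety along a weak factorization of $\f$. I consider divisorial embeddings $X\subset Y$ such that $kK_Y+(k+1)X$ is trivial near $X$. For $k=1$ this means that a volume form has a double pole along $X$, where the Calabi--Yau pairs of \cite{ACM} have a simple one. A blow up of $X$ is easily lifted to $Y$. The main point, Proposition~\ref{prop:down}, is that a blow down lifts as well, unless $Y$ is birational to $X\times\P^1$ with $X$ as a section. This gives Theorem~\ref{th:1}. For $d>\frac{n+1}2$ there is a whole vector space of such embeddings. A stringy Euler number jumps along the dual variety of $X$, and biduality gives Theorem~\ref{th:2}.

Some of the ingredients have a long history. The comparison between the contractions of a variety and those of an ample divisor is studied in \cite{Wi}. Normal sequences and weighted cones are the standard tools in the study of extensions of projective varieties, \cite{Bad}. The recovery of a variety from its dual is the idea behind the Torelli theorems of \cite{An} and \cite{CG}.

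\section{Preliminaries}

All varieties are complex. The topological Euler characteristic is denoted by $\chi$, and $\int d\chi$ is the corresponding integral of constructible functions.

\begin{definition}\label{def:CE}
A birational map $\f:X\rat X'$ between hypersurfaces of $\P^n$ \emph{extends} if it is the restriction of a birational map $\P^n\rat\P^n$ that is an isomorphism at the generic point of $X$. The hypersurfaces are CE if some birational map between them extends.
\end{definition}

Besides weak factorization, \cite{AKMW}, I use the following three results.

\begin{theorem}\label{th:known}
Let $Y$ be a smooth projective variety and $X\subset Y$ a smooth prime divisor.
\begin{enumerate}
\item Let $M$ be an ample Cartier divisor, $q$ a positive integer, and $L=M+q(K_Y+X)$. Assume that $X$ is not in the stable base locus of $L+\delta M$ for any rational $\delta>0$. Then $H^0(Y,L)\to H^0(X,L_{|X})$ is surjective.
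\item If $M$ is an ample $\Q$-divisor, then the supremum of the $\tau$ such that $M+\tau(K_Y+X)$ is pseudoeffective is rational or infinite.
\item For $x\in Y$, the moving Seshadri constant $\epsilon(\|D\|;x)$ is a continuous function of $D\in N^1(Y)_\R$, positive exactly when $x\notin\mathbf B_+(D)$. Let $\pi:Y'\to Y$ be a birational morphism from a smooth projective variety, which is an isomorphism over a neighbourhood of $x$. If $\pi^*D=H+G$, with $H$ an ample $\Q$-divisor and $G$ effective and missing $x$, then $\epsilon(\|D\|;x)\geq\inf_{C\ni x}H\cdot C/\mult_xC$.
\end{enumerate}
\end{theorem}

The first is the case with no further boundary of the extension theorem \cite[Theorem 6.3]{HM}, see also \cite[Theorem 3.4]{CL}. The second is \cite[Corollary 1.1.7]{BCHM}, applied to a klt boundary $\Q$-linearly equivalent to $X+\delta M$. The third is \cite[Definition 6.1 and Theorem 6.2]{ELMNP}.

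\begin{definition}[\cite{Bat}]
Let $(V,\Delta)$ be a klt pair, with $\Delta$ not necessarily effective. On a log resolution $\rho:V'\to V$ write $K_{V'}=\rho^*(K_V+\Delta)+\sum(b_i-1)E_i$. The \emph{stringy Euler number} $\st(V,\Delta)$ is the integral over $V'$ of the function $q\mapsto\prod_{E_i\ni q}b_i^{-1}$. The \emph{local stringy Euler number} at $p\in V$ is the integral of the same function over $\rho^{-1}(p)$.
\end{definition}

These numbers are independent of the resolution, and the local one depends only on the analytic germ of the pair. The number $\st(V,\Delta)$ is the integral of the local numbers. Under a proper crepant birational morphism, the local number at $p$ is the integral of the local numbers on the fibre over $p$.

Fix an integer $k\geq1$. In this section and in the next, $X$ is a smooth projective rationally connected variety of dimension $m\geq3$.

\begin{definition}\label{def:ext}
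An \emph{extension} of $X$ is a smooth projective variety $Y$ containing $X$ as a divisor, with normal bundle $N$, together with an isomorphism $N^{-1}\cong\omega_X^k$, such that
\begin{itemize}
\item[(i)] $kK_Y+(k+1)X\sim E$, with $E$ effective and disjoint from $X$;
\item[(ii)] $\Pic Y\to\Pic X$ is surjective.
\end{itemize}
Two extensions are \emph{equivalent} if there is an isomorphism between Zariski neighbourhoods of $X$ inducing the identity on $X$ and on $N$. A \emph{modification} of $Y$ is a birational morphism $Y'\to Y$ from a smooth projective variety, which is an isomorphism over a neighbourhood of $X$.
\end{definition}

A modification is an equivalent extension, and equivalent extensions have a common modification. A variety that is singular away from $X$ is regarded as an extension when its resolution is one.

\begin{remark}\label{rem:nu}
A rational function on $Y$ that is regular near $X$ is constant. Indeed, after subtracting a constant it vanishes on $X$, and its leading term would be a pluricanonical form on $X$. So $E$ is the only divisor in its linear equivalence class with support disjoint from $X$. Modifications are therefore crepant for $(Y,-\frac1kE)$, and the number
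$$\nu(Y):=\st\bigl(Y,-\tfrac1kE\bigr)-(k+1)\chi(X)$$
depends only on the equivalence class of $Y$.
\end{remark}

Next I attach infinitesimal invariants to $Y$. Consider the truncated graded algebra $\O_X\oplus\omega_X^k\oplus\omega_X^{2k}$, and let $\g_j$ be the sheaf of its derivations of degree $j$. Then
$$0\to\omega_X^k\to\g_1\to T_X\otimes\omega_X^k\to0,\qquad \g_2=T_X\otimes\omega_X^{2k}.$$
The filtered automorphisms inducing the identity on the graded pieces are the $\exp(\xi_1+\xi_2)$, with $\xi_j\in\g_j$. They form a sheaf of groups $\G_X$. \'Etale coordinates $(x_1,\dots,x_m,t)$ on $Y$, with $X=(t=0)$, identify $\O_Y/\I_X^3$ locally with this algebra. The transition maps give classes
$$\theta(Y)\in H^1(X,\G_X),\qquad \eta(Y)\in H^1(X,T_X\otimes\omega_X^k),$$
where $\eta(Y)$ is the image of $\theta(Y)$. Up to sign, $\eta(Y)$ is the class of the normal sequence of $X$ in $Y$. In particular it vanishes if a neighbourhood of $X$ retracts onto $X$.

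\begin{lemma}\label{lem:pull}
Let $\beta:X'\to X$ be a birational morphism of smooth projective varieties. A section of $\g_j$ on an open set $V\subset X$ defines a regular section of $\g_j$ on $\beta^{-1}(V)$. This gives maps $\beta^\sharp$ on $H^1(\G)$ and on $H^1(T\otimes\omega^{jk})$, compatible with composition. The latter are linear and injective.
\end{lemma}
\begin{proof}
Choose local volume forms on $X$ and $X'$. Let $t$, $t'$ be their $k$-th powers and $J$ the Jacobian, so that $t=J^kt'$. The sheaf $\g_j$ is generated by the $t^j\partial$, where $\partial$ is a vector field on $X$ extended by $\partial t=0$, and for $j=1$ by $t^2\partial_t=J^kt'^2\partial_{t'}$.

The contraction of $J\partial$ with the volume form of $X'$ is the pull back of an $(m-1)$-form on $X$. So $J\partial$ is regular and tangent to every exceptional divisor, and hence $\partial J$ is regular. It follows that
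$$t^j\partial u=t'^jJ^{kj}\partial u\quad(u\in\O_{X'}),\qquad t^j\partial t'=-k\,t'^{j+1}J^{kj-1}\partial J$$
are regular. By Hartogs' theorem $\beta_*(T_{X'}\otimes\omega_{X'}^{jk})=T_X\otimes\omega_X^{jk}$, and injectivity follows from the Leray spectral sequence.
\end{proof}

Let $\beta:X'\to X$ be the blow up of a smooth irreducible subvariety $Z$ of codimension $c\geq2$, with exceptional divisor $F$, and set $w=k(c-1)$. Given an extension $Y$ of $X$, blow up $Z$ in $Y$, with exceptional divisor $F_1$. The strict transform of $X$ is $X'$. Then, for $j=1,\dots,w-1$, blow up $F_j\cap X'=F$, with exceptional divisor $F_{j+1}$. Call the result $Y^Z$.

\begin{lemma}\label{lem:up}
$Y^Z$ is an extension of $X'$, with $\theta(Y^Z)=\beta^\sharp\theta(Y)$ and $\nu(Y^Z)=\nu(Y)$.
\end{lemma}
\begin{proof}
The divisor $F_j$ has discrepancy $c+j-1$, and multiplicity $j$ in the pull back of $X$. Hence
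$$kK_{Y^Z}+(k+1)X'\sim E+\sum_{j}(w-j)F_j.$$
Only $F_w$ meets $X'$, and it cuts out $F$. This gives (i) and (ii). The conormal bundle of $X'$ is $\beta^*\omega_X^k(wF)=\omega_{X'}^k$.

Take coordinates on $Y$ with $Z=(x_1=\dots=x_c=t=0)$. Up to the order of the variables,
$$x_1,\ x_2/x_1,\ \dots,\ x_c/x_1,\ x_{c+1},\ \dots,\ x_m,\ t/x_1^w$$
are coordinates on $Y^Z$ along $X'$. Off $F$ the two systems give the same trivialization. So the transition maps are the same, and $\theta(Y^Z)=\beta^\sharp\theta(Y)$.

To compute $\nu$ assume that $E$ has simple normal crossings. The number attached to $F_j$ is $b_j=c-j/k$. Over a point of $Z$ the divisor $F_1$ is a $\P^c$, the other $F_j$ are $\P^1$-bundles over $\P^{c-1}$, and consecutive divisors meet in a $\P^{c-1}$. So this fibre contributes
$$\frac1{b_1}+\sum_{j=1}^{w-1}\frac c{b_jb_{j+1}}+\frac c{b_w}=\frac1{b_1}+ck\Bigl(1-\frac1{b_1}\Bigr)+c=1+(k+1)(c-1).$$
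Since $\chi(X')=\chi(X)+(c-1)\chi(Z)$, the number $\nu$ is unchanged.
\end{proof}

\section{Lifting blow downs}

Throughout this section $Y$ is an extension of $X$ with $\eta(Y)\neq0$.

\begin{lemma}\label{lem:adj}
Let $M$ be an ample $\Q$-divisor on $Y$, and set $L_\tau=M+\tau(K_Y+X)$. Let $\tau>0$ be rational.
\begin{enumerate}
\item If $L_\tau$ is pseudoeffective, then $H^0(Y,pL_\tau)\to H^0(X,pL_{\tau|X})$ is surjective whenever $p>0$, $pM$ is Cartier and $p\tau$ is an integer.
\item Assume that $L_{\tau|X}\sim_\Q\beta^*A$, where $\beta:X\to B$ is a birational morphism onto a smooth projective variety and $A$ is ample. Then either $L_{\tau'}$ is pseudoeffective for some $\tau'>\tau$, or all of the following hold: $k=1$, $\beta$ is not an isomorphism, and $\beta$ extends to a morphism from a modification of $Y$ to $B$, with general fibre $\P^1$.
\end{enumerate}
\end{lemma}
\begin{proof}
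(1) For rational $\delta>0$ the divisor $L_\tau+\delta M$ is big. So it is $\Q$-linearly equivalent to $G+aX$, with $a\geq0$ and $G$ effective and not containing $X$. By (i) it is also equivalent to $(1+\delta)M+\frac\tau kE-\frac\tau kX$, hence to $G'-\frac\tau kX$, with $G'$ effective and not containing $X$. A convex combination of the two is effective and does not contain $X$. Now apply Theorem~\ref{th:known}(1).

(2) Assume that the pseudoeffective threshold $\tau_1$ is at most $\tau$. It is rational by Theorem~\ref{th:known}(2), and $L=L_{\tau_1}$ is pseudoeffective but not big. The divisor $L_{|X}$ is the pull back of an ample divisor on $B_1$, where $B_1=X$ if $\tau_1<\tau$ and $B_1=B$ if $\tau_1=\tau$. By (1), for $p$ large and divisible $|pL|$ has no base point on $X$, and it restricts to the morphism $X\to B_1$.

Resolve the base ideal by a modification $\pi:Y'\to Y$ that is an isomorphism off the base locus. Let $h$ be the resulting morphism and $G$ the fixed part. As $L$ is not big, $\dim h(Y')\leq m$, and so $h(Y')=h(X)=B_1$. If $X\to B_1$ were an isomorphism, $h$ would be a retraction, contradicting $\eta(Y)\neq0$. Thus $B_1=B$ and $\beta$ is not an isomorphism.

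Since $X$ is a rational section of $h$, the general fibre $\Gamma$ is a smooth connected curve with $X\cdot\Gamma=1$. Moreover $G\cdot\Gamma=0$, for otherwise $L$ would be big. So $\Gamma$ misses $G$ and is a curve in $Y$ with $L\cdot\Gamma=0$. This gives $(K_Y+X)\cdot\Gamma<0$, hence $\Gamma\cong\P^1$ and $K_Y\cdot\Gamma=-2$. Finally $0\leq E\cdot\Gamma=1-k$.
\end{proof}

The next statement is a Lefschetz theorem for ample cones. Note that $X$ need not be nef, or even big, in $Y$.

\begin{proposition}\label{prop:ample}
Every ample $\Q$-divisor on $X$ is $\Q$-linearly equivalent to the restriction of an ample $\Q$-divisor on a modification of $Y$.
\end{proposition}
\begin{proof}
Let $\A\subset N^1(X)_\R$ be the set of restrictions of ample classes on modifications of $Y$. By (ii) it is a nonempty open subset of the ample cone, and its rational points are restrictions of rational ample classes. Numerical and $\Q$-linear equivalence agree on $X$. It is therefore enough to prove that $\A$ is closed in the ample cone. Let $\alpha\in\overline\A$ be ample, and fix a rational $\tau>0$ such that $\alpha+\tau K_X$ is ample.

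\begin{claim}
$\alpha+\tau K_X\in\overline\A$.
\end{claim}
\begin{proof}[Proof of the claim]
By approximation I may assume that $\alpha=M_{|X}$, for an ample $\Q$-divisor $M$ on a modification. By Lemma~\ref{lem:adj}(2), with $\beta$ the identity, $L_\tau$ is pseudoeffective. By Lemma~\ref{lem:adj}(1) a multiple of $L_\tau$ has no base point on $X$. On a further modification its moving part is nef, and restricts to the same multiple of $\alpha+\tau K_X$.
\end{proof}

So there are modifications $\pi_j:Y_j\to Y$ and ample $\Q$-divisors $M_j$ on $Y_j$ with $M_{j|X}\to\alpha+\tau K_X$. Set
$$H_j=M_j+\tfrac\tau kX,\qquad D_j=\pi_{j*}H_j.$$
Since $X_{|X}\sim-kK_X$, the classes $H_{j|X}=D_{j|X}$ converge to $\alpha$. For $j\gg0$ they are ample. Then $H_j$ is nef and stays nef when $M_j$ is slightly perturbed, so $H_j$ is ample.

Let $C\subset Y_j$ be an irreducible curve through a point $x\in X$. If $C\not\subset X$, then $H_j\cdot C\geq\frac\tau k\mult_xC$. If $C\subset X$, then $H_j\cdot C\geq\epsilon\mult_xC$ for a constant $\epsilon>0$ and all $j\gg0$, because $\alpha$ is ample. The divisor $\pi_j^*D_j-H_j$ is effective and disjoint from $X$. By Theorem~\ref{th:known}(3),
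\begin{equation}\label{eq:ses}
\epsilon(\|D_j\|;x)\geq\min\{\epsilon,\tau/k\}\qquad\text{for all }x\in X\text{ and }j\gg0.
\end{equation}

\begin{claim}
The classes $D_j$ are bounded in $N^1(Y)_\R$.
\end{claim}
\begin{proof}[Proof of the claim]
Fix an ample divisor $A$ on $Y$ and set $\Lambda_j=\pi_j^*A+H_j$. Filter $H^0(Y_j,p\Lambda_j)$ by the order of vanishing along $X$. The $i$-th graded piece embeds in $H^0(X,p\Lambda_{j|X}+ikK_X)$. The classes $\Lambda_{j|X}$ are bounded, so the integers $c_1,c_2$ below can be chosen independent of $j$.

Intersecting with a free rational curve of $X$ shows that this group vanishes for $i>c_1p$. For $i\leq c_1p$ the divisor has degree at most $c_2p$ in a fixed projective embedding of $X$. A nonzero section then vanishes to order at most $c_2p$ at a given point, so the group has dimension at most $\binom{c_2p+m}m$. It follows that the volumes $\Lambda_j^{m+1}$ are bounded. Since $D_j$ is pseudoeffective and $A^m\cdot D_j\leq\Lambda_j^{m+1}$, the claim follows.
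\end{proof}

Let $D$ be a limit point of the $D_j$. Then $D_{|X}=\alpha$, and $\mathbf B_+(D)\cap X=\emptyset$ by \eqref{eq:ses} and continuity. Write $D=A'+D'$, with $A'$ an ample class and $D'$ a $\Q$-divisor whose stable base locus misses $X$. On a modification $\pi$ one has $\pi^*D'\sim_\Q P+G$, with $P$ semiample and $G$ disjoint from $X$. Subtracting a small exceptional divisor from $\pi^*A'+P$ gives an ample class that restricts to $\alpha$. Thus $\alpha\in\A$.
\end{proof}

\begin{proposition}\label{prop:down}
Let $\beta:X\to B$ be the blow up of a smooth projective variety $B$ along a smooth irreducible subvariety $Z$ of codimension $c\geq2$. Then one of the following holds.
\begin{itemize}
\item[(a)] $Y$ is equivalent to $T^Z$, for an extension $T$ of $B$.
\item[(b)] $k=1$ and, after a modification, $\beta$ extends to a morphism $h:Y\to B$ with general fibre $\P^1$.
\end{itemize}
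\end{proposition}
\begin{proof}
Let $F$ be the exceptional divisor and $w=k(c-1)$. Choose an ample divisor $A$ on $B$ such that $\beta^*A-K_X$ is ample. By Proposition~\ref{prop:ample} I may assume that $\beta^*A-K_X\sim_\Q M_{|X}$, with $M$ ample on $Y$. Suppose that (b) fails. By Lemma~\ref{lem:adj}(2), for $p$ large and divisible both
$$L=pM+p(K_Y+X)\qquad\text{and}\qquad L'=L+k(K_Y+X)$$
are pseudoeffective. By Lemma~\ref{lem:adj}(1) their sections restrict onto
$$H^0(X,L_{|X})=H^0(B,pA),\qquad H^0(X,L'_{|X})=H^0(B,pA+kK_B).$$
I may assume that $pA$ and $pA+kK_B$ are very ample.

By (i), $L+E\sim L'+X$. So $|L+E|$ has no base point on $X$, induces $\beta$ on $X$, and has members containing $X$. After a modification it defines a morphism whose image is larger than the image of $X$. Its Stein factorization is then a birational morphism $h:Y\to T$ onto a normal projective variety, with $B\subset T$ and $h_{|X}=\beta$.

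\begin{claim}
$T$ is smooth along $B$, and the conormal bundle of $B$ is $\beta_*N^{-1}=\omega_B^k$.
\end{claim}
\begin{proof}[Proof of the claim]
Let $b\in B$ and let $I\subset\O_{T,b}$ be the ideal of $B$. The symbolic power $I^{(j)}$ consists of the functions whose pull back vanishes to order at least $j$ along $X$. Taking leading terms gives an injection
$$I^{(j)}/I^{(j+1)}\to(\beta_*N^{-j})_b=(\omega_B^{jk})_b.$$
Choose a section $s_0$ of $L+E$ and a section $s'$ of $L'$ whose restrictions, seen on $B$, do not vanish at $b$. Let $s_X$ be the section defining $X$. Then $t=s_Xs'/s_0$ belongs to $I$, and its leading term generates $(\omega_B^k)_b$. Therefore $I^{(j)}=(t^j)+I^{(j+1)}$, and so $I=(t)+I^{(j)}$ for every $j$.

The normal variety $T$ is analytically irreducible. By Chevalley's theorem every power of the maximal ideal contains some $I^{(j)}$, \cite[Chapter VIII, \S\S5, 13]{ZS}. Krull's intersection theorem gives $I=(t)$. So $B$ is a smooth Cartier divisor, with the stated conormal bundle.
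\end{proof}

After resolving $T$ away from $B$ and modifying $Y$, I may assume that $T$ is smooth. The divisor $h_*E\sim kK_T+(k+1)B$ is effective, does not contain $B$, and has trivial restriction to $B$. So it misses $B$, and (i) holds for $T$.

Write $h^*B=X+G$. The restrictions to $X$ of $K_{Y/T}$ and $G$ are effective. By adjunction they are linearly equivalent, and therefore equal, to $(k+1)(c-1)F$ and $wF$. Thus the $h$-exceptional divisors meet $X$ only along $F$. If $D$ is a divisor on $Y$ with $D_{|X}\sim\beta^*D_B$, then $h^*h_*D-D$ restricts to a multiple of $F$, and so $(h_*D)_{|B}\sim D_B$. This proves (ii) for $T$.

It remains to identify $Y$. The morphism $h$ is \'etale along $X\setminus F$, so it is an isomorphism over a neighbourhood of $B\setminus Z$. Hence $G_0=G_{\rm red}$ maps into $Z$, and $\I_Z\cdot\O_Y\subset\O_Y(-G_0)$. The left hand side restricts on $X$ to $\O_X(-F)$. This forces $G_{0|X}=F$, and near $X$
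$$G=wG_0,\qquad \I_Z\cdot\O_Y=\O_Y(-G_0).$$
So, near $X$, the morphism $h$ lifts to the blow up of $T$ along $Z$. Suppose that it lifts to the $j$-th blow up in the construction of $T^Z$, with $F_j$ pulling back to $G_0$ and $X$ to $X+(w-j)G_0$. If $j<w$, the ideal of $F_j\cap X$ pulls back to $\O_Y(-G_0)$, and the same statement holds for $j+1$. For $j=w$ this gives a birational morphism from a neighbourhood of $X$ to $T^Z$, which is the identity on $X$ and pulls $X$ back to $X$. It is \'etale along $X$, hence an isomorphism near $X$.
\end{proof}

Case (b) is a form of the Serre construction, and $\nu(Y)$ can be read on $Z$. To state this I need some notation. For $k=1$ and $c=2$, the map $T_X\to\O_F(F)$ and relative duality give a linear map
$$\sigma:H^1(X,T_X\otimes\omega_X)\to H^1(F,\omega_F)\to H^0(Z,R^1\beta_*\omega_F)=H^0(Z,\omega_Z).$$
Classes pulled back from $B$ vanish locally over $B$, so $\sigma\circ\beta^\sharp=0$.

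Let $C$ be an effective divisor on $Z$, with local equation $\gamma$. The hypersurface
$$U=(xu+yv+\gamma=0)\subset\C^4\times Z$$
is the total space of a deformation of the threefold node, so it has canonical singularities. For $z\in C$ let $e_C(z)$ be its local stringy Euler number at $(0,z)$, and set $\psi(C)=\int_Ce_C\,d\chi$.

\begin{lemma}\label{lem:scroll}
In case (b) of Proposition~\ref{prop:down} one has $c=2$ and $\sigma(\eta(Y))\neq0$. If $C$ is the divisor of $\sigma(\eta(Y))$, then $\nu(Y)=\psi(C)-2\chi(Z)$.
\end{lemma}
\begin{proof}
The variety $Y$ is birational over $B$ to $B\times\P^1$, so $R^1h_*\O_Y=0$. The sheaf $\F=h_*\O_Y(X)$ therefore sits in an exact sequence
$$0\to\O_B\to\F\to\beta_*N=\I_Z^{c-1}\otimes\omega_B^{-1}\to0.$$
Since $N$ is generated over $B$, so is $\O_Y(X)$. A splitting of the sequence would define a $B$-morphism from a neighbourhood of $X$ to $\P(\beta_*N)$. Its image would lie in the closure of $B\setminus Z$, which is $X$, so it would be a retraction. Hence the sequence does not split.

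As $H^1(B,\omega_B)=0$, its class gives a nonzero section of $\mathcal Ext^2(\O_B/\I_Z^{c-1},\omega_B)$. This sheaf is zero for $c\geq3$, and it is $\omega_Z$ for $c=2$. So $c=2$. In analytic coordinates $(x,y,z)$ on $B$, with $Z=(x=y=0)$, the variety $P=\P(\F)$ is
$$(xu+yv+\gamma(z)s=0)\subset B\times\P^2,$$
with $\gamma\neq0$ and $X=(s=0)$. It is normal and Gorenstein, and it is smooth where $(u,v)\neq(0,0)$. The birational morphism $Y\to P$ is the identity on $X$ and pulls $X$ back to $X$. So it is an isomorphism near $X$.

Use the coordinates $(y,v/u,z,s/u)$ on the chart $u\neq0$, and $(x,u/v,z,s/v)$ on the chart $v\neq0$. The functions $u/v$ and $z$ on $X$ have the same lift in both. The function $x$ lifts to $x+\gamma s/u$ in the first and to $x$ in the second. Locally over $B$, the class $\eta(Y)$ is thus represented by
$$\pm\,\gamma\cdot\frac vu\cdot\frac sv\,\partial_x .$$
On each fibre of $F\to Z$ the cocycle $\frac vu\cdot\frac sv\partial_x$ generates $H^1(\P^1,\O(-2))$. Hence $\sigma(\eta(Y))$ is a unit times $\gamma$, and $C=(\gamma=0)$.

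Outside a subset of codimension two, $P$ is the projectivization of a rank two bundle with determinant $\omega_B^{-1}$. So $K_P+2X\sim0$. By Remark~\ref{rem:nu}, $E=K_{Y/P}$, and so $\st(Y,-E)=\st(P)$. The fibre of $P$ over a point of $B\setminus C$ contributes $2$ to this number. The fibre over $z\in C$ is a plane and contributes $2+e_C(z)$. Therefore $\st(P)=2\chi(B)+\psi(C)$. To conclude, note that $\chi(X)=\chi(B)+\chi(Z)$.
\end{proof}

For a vector space $W$, let $\P_W$ be the projective space whose linear forms are the elements of $W$. For a subvariety $V\subset\P_W$, let $V^\vee\subset W$ be the affine cone over its dual variety.

\begin{lemma}\label{lem:dual}
Let $W$ be a finite dimensional vector space and $\sigma:W\to H^0(Z,\omega_Z)$ a nonzero linear map. There are finitely many subvarieties $V_j\subset\P_W$, of dimension at most $\dim Z$, with the following property. For $g\in W\setminus\bigcup V_j^\vee$ the form $\sigma(g)$ is nonzero, and $\psi(C_g)$ is independent of $g$, where $C_g$ is the divisor of $\sigma(g)$.
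\end{lemma}
\begin{proof}
Let $\mu:\tilde Z\to Z$ be a log resolution of the linear system. Then $\mu^*C_g=\Phi+M_g$, where $\Phi+K_{\tilde Z/Z}$ has simple normal crossing support $\Sigma$, and $M_g=\rho^*(g=0)$ for a morphism $\rho:\tilde Z\to\P_W$.

Let $S$ be $\tilde Z$ or an intersection of components of $\Sigma$. By generic smoothness $S$ is a finite union of smooth irreducible locally closed sets, each mapped submersively by $\rho$ onto a smooth locally closed subset of $\P_W$. Let the $V_j$ be the closures of all these images, for all $S$. If $g\notin\bigcup V_j^\vee$, then $M_g$ is transversal to every $S$. So $\sigma(g)\neq0$ and $\Sigma+M_g$ has simple normal crossings. The varieties $S\cap M_g$ form smooth proper families over the connected set $W\setminus\bigcup V_j^\vee$. Hence the Euler characteristics of the open strata of $\Sigma+M_g$ do not depend on $g$.

Locally over $Z$ consider $\tilde U=(xu+yv+\gamma\circ\mu=0)\subset\C^4\times\tilde Z$. By adjunction $(\tilde U,-K_{\tilde Z/Z})\to U$ is crepant, and its fibre over $(0,z)$ is $0\times\mu^{-1}(z)$. Thus $\psi(C_g)$ is the integral, over $q\in\mu^{-1}(C_g)$, of the local number of this pair at $(0,q)$. The germ of the pair at $(0,q)$ is $(xu+yv+\prod z_i^{a_i}=0)$, with the divisor $-\sum k_i(z_i=0)$. Here $a_i$ and $k_i$ are the multiplicities in $\mu^*C_g$ and $K_{\tilde Z/Z}$ of the components through $q$. So the local number depends only on the stratum containing $q$, and not on $g$.
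\end{proof}

\section{Smooth hypersurfaces}

In this section I prove Theorems~\ref{th:1} and~\ref{th:2}. Let $X=(f=0)\subset\P^n$, $n\geq4$, be a smooth hypersurface of degree $d\leq n$. Then $m=n-1$, the variety $X$ is Fano, and $\Pic X$ is generated by $\O_X(1)$. Set
$$r=n+1-d,\qquad e=d-kr,$$
fix an isomorphism $\omega_X\cong\O_X(-r)$, and assume that $kr\geq2$. Let $W$ be the space of forms of degree $e$, with $W=0$ if $e<0$. By the Euler sequence $H^0(X,T_{\P^n}(-j)_{|X})=0$ for $j\geq2$. So the normal sequence of $X$ gives an inclusion
$$W\subset H^1(X,T_X\otimes\omega_X^k).$$

\begin{lemma}\label{lem:class}
Every extension $Y$ of $X$ is equivalent to a hypersurface
$$(f+tg+t^2g_2+\cdots=0)\subset\P(1^{n+1},kr),$$
where $t$ has weight $kr$ and $X=(t=0)$. Up to a universal sign, $\eta(Y)=g\in W$.
\end{lemma}
\begin{proof}
The bundle $N$ is ample. So $Y$ has a birational contraction onto a normal projective variety $Y_0$, which is an isomorphism near $X$ and makes $X$ ample, \cite[Theorem III.4.2]{Ha}. Let $D$ be a Weil divisor on $Y_0$. All line bundles on $X$ have vanishing $H^1$, so the maps
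$$H^1(Y_0,D-(j+1)X)\to H^1(Y_0,D-jX)$$
are surjective. These groups vanish for $j\gg0$, by the lemma of Enriques--Severi--Zariski, and therefore for all $j$. It follows that $H^0(Y_0,D)\to H^0(X,D_{|X})$ is surjective.

By (ii) there is a divisor $H$ restricting to $\O_X(1)$. Then $X-krH$ has a section with no zero on the ample divisor $X$, so $X\sim krH$. Let $R=\bigoplus_jH^0(Y_0,jH)$ and let $t\in R_{kr}$ define $X$. Then $Y_0=\operatorname{Proj}R$ and $R/tR=\C[x_0,\dots,x_n]/(f)$. Hence $R$ is generated by $t$ and the $x_i$, with a single relation, which reduces to $f$ modulo $t$. Rescale $t$ so that it induces the given isomorphism $N^{-1}\cong\omega_X^k$.

On the chart $x_i=1$, $f_j:=\partial f/\partial x_j\neq0$, use $t$ and the variables other than $x_i,x_j$ as coordinates. Solving the equation changes $x_j$ by $-tg/f_j$ to first order. The resulting cocycle is the coboundary of $g$ in the normal sequence.
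\end{proof}

For $g\in W\setminus\{0\}$ set
$$Y_g=(f+tg=0)\subset\P(1^{n+1},kr),\qquad D_g=(g=0)\subset\P^n.$$
The projection $Y_g\rat\P^n$ is birational. It is an isomorphism at the generic point of $X$ and the identity on $X$. If $e=0$, then $Y_g\cong\P^n$ is an extension with $E=0$.

If $e\geq1$, embed $X\subset\P^n\subset\P_W$ by the forms of degree $e$. Then $X^\vee$ is an irreducible hypersurface. Indeed, for $e=1$ the Gauss map of $X$ is finite, and for $e\geq2$ the image of $X$ contains no line. For general $g\in X^\vee$ the only singularity of $X\cap D_g$ is one node, \cite{La}. Let $W^\circ$ be the set of $g\neq0$ such that $D_g$ is smooth and $X\cap D_g$ is smooth or has just one node. By biduality $X^\vee\neq(\P^n)^\vee$. So $W^\circ$ contains dense open subsets of both $W$ and $X^\vee$.

\begin{lemma}\label{lem:jump}
Let $e\geq1$ and $g\in W^\circ$. Then $Y_g$ is an extension of $X$. The number $\nu(Y_g)$ has a constant value on $W^\circ\setminus X^\vee$, and never takes this value on $W^\circ\cap X^\vee$.
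\end{lemma}
\begin{proof}
Let $Y$ be the blow up of $\P^n$ along $X\cap D_g$. It is the hypersurface $(fu+gv=0)$ in a $\P^1$-bundle over $\P^n$, and it is smooth along the disjoint divisors $X=(v=0)$ and $D_g=(u=0)$. Near $X$ it is isomorphic to $Y_g$, and $kK_Y+(k+1)X\sim D_g$. Condition (ii) is clear. If $g\notin X^\vee$, then $Y$ is smooth and
\begin{equation}\label{eq:st}
\st\bigl(Y,-\tfrac1kD_g\bigr)=n+1+\chi(X\cap D_g)-\frac{\chi(D_g)}{k+1},
\end{equation}
which does not depend on $g$.

If $g\in X^\vee$, then $Y$ has exactly one node. Blowing it up gives an extension. The exceptional divisor is a smooth quadric $Q$ of dimension $n-1$, with discrepancy $n-2$. So the stringy Euler number differs from \eqref{eq:st} by $\chi(Q)/(n-1)$ modulo integers. Here $\chi(Q)=n$ for $n$ even and $\chi(Q)=n+1$ for $n$ odd. As $n\geq4$, the difference is not an integer.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{th:1} and~\ref{th:2}]
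Let $\f:X\rat X'$ be a birational map between smooth hypersurfaces as in either theorem. Replacing $\f$ with its inverse if needed, I may assume that $d\geq d'$. Primes denote the objects attached to $X'$.

If $d\geq n+1$, then $X$ is not uniruled, so also $d'\geq n+1$. Both canonical divisors are nef, so $\f$ is an isomorphism in codimension one. It preserves the ample generator of the Picard group, and hence it is linear.

From now on $d\leq n$. By \cite{AKMW}, $\f$ factors through smooth projective varieties
$$X=X_0,\ X_1,\ \dots,\ X_l=X',$$
where each step is a blow up or a blow down with smooth irreducible centre. Say that an extension $Y_0$ of $X$ is \emph{carried} to $X_i$ if there are extensions $Y_j$ of $X_j$, for $j\leq i$, such that consecutive ones are related by the operation $Y\mapsto Y^Z$, up to equivalence. In this case $\nu(Y_0)=\nu(Y_i)$, by Lemma~\ref{lem:up}. Moreover there is a birational map $Y_0\rat Y_i$ that is an isomorphism at the generic point of $X$ and induces $X\rat X_i$.

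Fix a smooth projective model $\tilde X$ dominating all the $X_j$. By Lemma~\ref{lem:pull}, the groups $H^1(X_j,T\otimes\omega^k)$ can be regarded as subspaces of $H^1(\tilde X,T\otimes\omega^k)$. By Lemma~\ref{lem:up}, $\theta(Y_0)$ and $\theta(Y_i)$ have the same pull back to $\tilde X$. In particular $\eta(Y_0)=\eta(Y_i)$.

\begin{case}[$2d=n+1$]
Take $k=1$. Then $e=0$, and $\P^n$ is an extension of $X$ with $\eta\neq0$. Suppose that it is carried to $X'$. By Lemma~\ref{lem:class} one has $W'\neq0$, so $d'=d$, and $Y_l$ is equivalent to $(f'+tg'=0)\cong\P^n$, with $g'$ a nonzero constant. Hence $\f$ extends.

Otherwise case (b) of Proposition~\ref{prop:down} occurs at some step. Then $X$ has the following property:
\begin{itemize}
\item[$(*)$] there is a birational map $\P^n\rat X\times\P^1$ that restricts on $X$ to $x\mapsto(x,\infty)$.
\end{itemize}
If $X'$ is a hyperplane, it satisfies $(*)$ by projection from a point. If $d'=d$, the argument above applied to $\f^{-1}$ shows that either $\f$ extends or $X'$ satisfies $(*)$. When both hypersurfaces satisfy $(*)$, the map $\f\times\mathrm{id}_{\P^1}$ gives the required Cremona transformation.
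\end{case}

\begin{case}[$2d>n+1$]
Here $r<d$. Let $k$ be the largest integer with $kr<d$. Then $e\geq1$ and $2kr\geq(k+1)r\geq d\geq3$. In particular $kr'\geq kr\geq2$, and $2kr>d$ unless $k=1$ and $d=2r$.

\begin{claim}
For every $g\in W^\circ$ the extension $Y_g$ is carried to $X'$.
\end{claim}
\begin{proof}[Proof of the claim]
Suppose that all these extensions are carried to $X_i$, and that one of them is not carried to $X_{i+1}$. Since $W^\circ$ spans $W$, one has $W\subset H^1(X_i,T\otimes\omega^k)$. By Lemma~\ref{lem:up}, Proposition~\ref{prop:down} and Lemma~\ref{lem:scroll}, the step is a blow down $X_i\to X_{i+1}$ with centre $Z$ of dimension $m-2$, the integer $k$ is $1$, and $\sigma$ is nonzero on $W$.

For $g\in W^\circ$ with $\sigma(g)\neq0$ case (a) is impossible, because $\sigma\circ\beta^\sharp=0$. So $\nu(Y_g)=\psi(C_g)-2\chi(Z)$. By Lemma~\ref{lem:dual} this number is constant on $W^\circ\setminus\bigcup V_j^\vee$, where $\dim V_j\leq m-2$. Lemma~\ref{lem:jump} then forces $X^\vee\subset V_j^\vee$ for some $j$. Equality holds, since $X^\vee$ is a hypersurface. Biduality gives $X=V_j$, which is impossible as $\dim X=m$.
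\end{proof}

By Lemma~\ref{lem:class} it follows that $W\subset W'$ inside $H^1(\tilde X,T\otimes\omega^k)$. If $d'<d$, then $e'<e$ and $\dim W'<\dim W$. So $d'=d$, and the inclusion is a linear isomorphism $W\to W'$, which I write $g\mapsto g'$.

\begin{claim}
For $g\in W^\circ$ the extension $Y_g$ is carried to $Y'_{g'}=(f'+tg'=0)$.
\end{claim}
\begin{proof}[Proof of the claim]
If $2kr>d$, the equation in Lemma~\ref{lem:class} is linear in $t$ for degree reasons. So let $k=1$ and $d=2r$. Then $n+1=3r$, $e=r\geq2$, and $Y_g$ is carried to
\begin{equation}\label{eq:quad}
f'+tg'+a(g)t^2=0,\qquad a(g)\in\C.
\end{equation}

First I show that $a$ is the restriction of a quadratic form on $W$. In the charts used in Lemma~\ref{lem:class}, the class $\theta(Y_g)$ is given by a cocycle $\exp(\xi_1+\xi_2)$, with $\xi_1$ linear and $\xi_2$ quadratic in $g$. The class of \eqref{eq:quad} is given by $\exp(\xi_1'+\xi_2'+a(g)\zeta)$, with $\xi_1'$ linear and $\xi_2'$ quadratic in $g$. Here $\zeta$ represents the image of $1$ under the injection $H^0(\O_{X'})\to H^1(X',T\otimes\omega^2)$. By Lemma~\ref{lem:pull}, $\zeta$ is not a coboundary on $\tilde X$.

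On a fixed cover of $\tilde X$ refining both systems of charts, the two cocycles differ by a $0$-cochain $\exp(u_1+u_2)$. In degree one this reads $\delta u_1=\xi_1'-\xi_1$. Now $H^0(\tilde X,\g_1)=0$, since $\tilde X$ has no holomorphic forms of degree $m$ or $m-1$. So $u_1$ is uniquely determined and depends linearly on $g$. In degree two one then gets
$$a(g)\zeta+Q(g)=\delta u_2,$$
where $Q$ is a quadratic map from $W$ to the $1$-cochains. Apply a linear functional that kills the coboundaries and takes the value $1$ on $\zeta$. This shows that $a$ is a quadratic form.

Assume that $a\neq0$, and regard it as a form on $W'$, with bilinear form $a(\cdot,\cdot)$. I show that \eqref{eq:quad} is smooth for general $g'$. If not, on a small open set of $W'$ where $a\neq0$, there is a singular point $x(g')\in\C^{n+1}\setminus\{0\}$ of $(f'+g'+a(g')=0)$ depending holomorphically on $g'$. Differentiating the equation in the direction $\dot g\in W'$ gives
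$$\dot g(x(g'))+2a(g',\dot g)=0.$$
So the image of the linear map $g'\mapsto a(g',\cdot)$ lies in the cone over the Veronese variety of degree $r\geq2$. That variety contains no line, so $x(g')$ is proportional to a fixed vector $p$. Then $dg'(p)$ is proportional to $df'(p)$ for all $g'$ in an open set, which is absurd.

For general $g$, the variety \eqref{eq:quad} is therefore a double cover of $\P^n$ branched along a smooth hypersurface of degree $d$. It has $E=0$ and Euler number $2(n+1)-\chi(X)$. Since $\nu$ is preserved and $\chi(X)=\chi(X')$, formula \eqref{eq:st} gives
$$n+1=\chi(X)+\chi(X\cap D_g)-\tfrac12\chi(D_g).$$
Let $h$ be the class of $D_g$, so that $X$ has class $2h$. The identity
$$\frac{2h}{1+2h}+\frac{2h}{1+2h}\cdot\frac h{1+h}=\frac{2h}{1+h},$$
multiplied by the Chern class of $\P^n$, gives $\chi(X)+\chi(X\cap D_g)=2\chi(D_g)$. Hence $\chi(D_g)=2r$. On the other hand $\chi(D_g)=3r+((1-r)^{3r}-1)/r$. So $(1-r)^{3r}=1-r^2$, which has no integer solution $r\geq2$. This proves that $a=0$.
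\end{proof}

For any $g\in W^\circ$ the composition $\P^n\rat Y_g\rat Y'_{g'}\rat\P^n$ is a Cremona transformation extending $\f$. This completes the proof of Theorem~\ref{th:1}.

Moreover $\nu(Y_g)=\nu(Y'_{g'})$ for $g\in W^\circ$. By Lemma~\ref{lem:jump} for $X'$, this number is constant as long as $g'\notin X'^\vee\cup(\P^n)^\vee$. By the same lemma for $X$, the isomorphism $W\to W'$ must then send $X^\vee$ into $X'^\vee\cup(\P^n)^\vee$. As $X^\vee$ is an irreducible hypersurface, its image equals one of these two sets. By biduality $X$ is isomorphic to $X'$ or to $\P^n$, and the latter has the wrong dimension. An isomorphism $X\cong X'$ preserves $\O(1)$, so it is linear. This proves Theorem~\ref{th:2}.
\end{case}
\end{proof}

\begin{corollary}\label{cor:cubic}
Two smooth hypersurfaces of $\P^4$, or of $\P^5$, are birational if and only if they are CE. For a smooth cubic fourfold $X$ the following are equivalent.
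\begin{enumerate}
\item $X$ is rational.
\item $X$ is CE to a hyperplane.
\item There are a proper closed subset $\Sigma\subset X$ and a family of rational curves in $\P^5$, with rational parameter space, such that exactly one curve passes through a general point, and the general curve meets $X\setminus\Sigma$ transversally in a single point.
\end{enumerate}
\end{corollary}
\begin{proof}
A quadric is a monoid, so it is CE to a hyperplane, see \cite{Me1}. For $n=4,5$ every degree $d\geq3$ satisfies $2d\geq n+1$. So Theorem~\ref{th:1} gives the first statement and the implication from (1) to (2). Given a Cremona transformation as in (2), take the preimages of the lines through a general point, and let $\Sigma$ be the set of points of $X$ where it is not an isomorphism. This gives (3). Finally, (3) makes $X$ birational to the parameter space.
\end{proof}

\begin{remark}
If the curves in (3) have degree $\delta$, their other $3\delta-1$ intersections with $X$ lie on $\Sigma$. So the congruences of \cite{RS} account for every smooth rational cubic fourfold, once their base surface is replaced by an arbitrary closed subset.

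For $d<\frac{n+1}2$ one has $W=0$ for every $k$, and the method gives nothing. I do not know whether Theorem~\ref{th:1} holds in that range. The first case is that of cubic fivefolds.
\end{remark}

\begin{example}
Two classical constructions illustrate case (b) of Proposition~\ref{prop:down}, with $k=1$.

Let $X\subset\P^5$ be a general cubic containing two disjoint planes. Its equation is
$$f_{2,1}(x,y)+f_{1,2}(x,y)=0,$$
where $x$ and $y$ are triples of variables and the indices are bidegrees. The blow up of $\P^5$ along the two planes is a $\P^1$-bundle over $B=\P^2\times\P^2$. The strict transform of $X$ is $(uf_{2,1}+vf_{1,2}=0)$, that is, the blow up of $B$ along the K3 surface $Z=(f_{2,1}=f_{1,2}=0)$. Here $C$ is empty, and Lemmas~\ref{lem:up} and~\ref{lem:scroll} read
$$\chi(\P^5)-2\chi(X)=6-54=-2\cdot24=-2\chi(Z).$$

Next let $Y\subset\P^5$ be a smooth quadric, $X\subset Y$ a general quadric section, and $\ell\subset X$ a general line. The projection from $\ell$ gives a morphism $Y^\ell\to\P^3$ with general fibre $\P^1$. It presents the strict transform of $X$ as the blow up of $\P^3$ along a curve $Z$ of genus two. The two planes of $Y$ through $\ell$ are contracted to two points of $Z$, and these form the canonical divisor $C$. The formula now reads
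$$\chi(Y)-2\chi(X)=6-0=2+4=\psi(C)-2\chi(Z).$$
\end{example}

\end{document}
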